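\documentclass[letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\dto}{\stackrel{d}{\longrightarrow}}
\newcommand{\Di}{\,\mathrm{d}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\err}{err}

\title[Heights of Multiset Permutations and Trees]{On the Height of Multiset Permutations and of Trees with Arbitrary Degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em Key words and phrases}: multiset permutation, random tree, degree sequence, height, diameter, terminal closer, continuum random tree}

\begin{document}

\begin{abstract}
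We determine the height of a uniformly random mapping or rooted tree with arbitrary prescribed in-degrees $m_1,\dots,m_n$, and the diameter of the corresponding unrooted tree. Put $\sigma^2=\sum_j m_j(m_j-1)$. The height equals the number of generations after which the branching process with the same degree distribution has survival probability $1/\sigma$, up to an error of order $n/\sigma$ with exponential tails. No assumption on the degrees is needed. We also find all limit laws of the error when $\sigma$ and $n/\sigma$ tend to infinity, and a necessary and sufficient condition for convergence to the Brownian continuum random tree. The starting point is an extension of the correspondence between cyclic points and terminal closers.
\end{abstract}

\maketitle

\section{Introduction}
Write $[n]=\{1,\dots,n\}$, and let $M$ be a multiset of size $n$ in which $j\in[n]$ has multiplicity $m_j$. Put $m_{n+1}=m_{n+2}=0$. We consider three types of structure with multiset $M$, indexed by $b\in\{0,1,2\}$:
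\begin{itemize}
\item Type $0$: the digraph with edges $i\to w_i$ of a \emph{multiset permutation} $w=(w_1,\dots,w_n)$ of $M$. The set of these permutations is denoted by $S_M$.
\item Type $1$: a \emph{rooted tree} on $[n+1]$ in which vertex $j$ has $m_j$ children.
\item Type $2$: an \emph{unrooted tree} on $[n+2]$ in which vertex $j$ has degree $m_j+1$.
\end{itemize}
The \emph{height} $H$ is, respectively, the largest distance to a cycle, the largest distance to the root, and half the diameter rounded down. Uniform mappings, parking functions, and all simply generated trees (including size-conditioned Galton--Watson trees) are mixtures of uniform structures of these types.

The height of a random tree is a classical subject. It is of order $\sqrt n$ in the finite variance case, by work of R\'enyi and Szekeres \cite{RS}, Flajolet and Odlyzko \cite{FO82}, and Aldous \cite{Aldous}; see \cite{Szekeres} for the diameter, \cite{FO90} for mappings, and \cite{BM} for prescribed degrees. The stable \cite{Duquesne}, Cauchy \cite{ADK} and condensation \cite{Kortchemski} regimes were each treated by a separate method, under regularity assumptions. Janson's survey \cite{Janson} raises the question of what happens in general.

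For general degrees, upper tail bounds were proved in \cite{AB,ABD} and, in the sharpest form known to us, by Blanc-Renaudie \cite{BR}. He bounds the height from above, up to a constant factor, by an integral closely related to \eqref{eq:metric} below. He also gives a sufficient integral condition for Gromov--Hausdorff convergence. Such integrals already govern the compactness of inhomogeneous continuum random trees \cite{AMP,BRcompact}. To our knowledge, neither the asymptotic value of the height nor its fluctuations were known for general degrees.

Section~\ref{sec:exact} contains the exact combinatorics. Section~\ref{sec:bounds} proves two-sided bounds that hold for every $M$. Section~\ref{sec:aa} derives limit laws and scaling limits, and applies them to connected multiset permutations and parking functions.

The main conclusion is as follows. Let $\sigma^2=\sum_j m_j(m_j-1)$. Let $Q(t)$ be the probability of surviving $t$ generations for the branching process whose offspring law is the empirical distribution of $m_1,\dots,m_n$. Then, uniformly over all $M$ with $\sigma>0$,
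\[
 H=\min\{t: Q(t)\le 1/\sigma\}+O_{\IP}(n/\sigma).
\]
Behind this formula is an exact identity. Buchanan, Burghart, Wagner and Yin \cite{BBWY} showed that the number of cyclic points of a random $w\in S_M$ has the same law as its number of \emph{terminal closers}, the length of the longest prefix without a repeated value. We show that the entire process of stripping leaves is obtained by iterating a single random function, the number of distinct values in a prefix. In type $0$, the number of terminal closers is the fixed point at which the iteration stops, and the height is the time taken to get there.

\section{Multiset permutations and trees}\label{sec:exact}

\subsection{Pruning}
A vertex $j$ with $m_j=0$ is a \emph{leaf}. A round of \emph{pruning} deletes all leaves at once. We prune until no leaf is left (type $0$), one vertex is left (type $1$), or at most two vertices are left (type $2$). In each case the number of rounds is $H$. For $0\le t\le H$, define $s_t$ by saying that $s_t+b$ vertices are left after $t$ rounds. Thus $s_0=n$.

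\subsection{Distinct values}
For $w\in S_M$, let $R_w(s)$ be the number of distinct values among $w_1,\dots,w_s$. The bijection below records the leaves layer by layer. Codes of this kind go back to Neville \cite{Neville}, and Deo and Micikevicius \cite{DM} used one to compute the diameter of a given tree. The point here is the recursion \eqref{eq:rec} and its probabilistic consequences.

\begin{theorem}\label{thm:code}
For each $b\in\{0,1,2\}$ there is a bijection from the structures of type $b$ with multiset $M$ onto $S_M$ such that a structure and its image $w$ satisfy
\begin{equation}\label{eq:rec}
 s_{t+1}=R_w(s_t)-b\qquad(0\le t<H).
\end{equation}
The height $H$ is the first $t$ for which $s_t\le0$ or $R_w(s_t)-b=s_t$.
\end{theorem}

\begin{proof}
We allow any ordered vertex set $V$ of size $n+b$ and use induction on $n$. If $n=0$, the code is the empty word. If $b=0$ and there are no leaves, the structure is a permutation of $V$, and its code is its list of values. If $b=2$ and $M$ has only one distinct value, the only structure is a star, and $S_M$ has one element.

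Otherwise, let $V'$ be the set of values occurring in $M$, and let $r=|V'|$. One round of pruning leaves a structure of the same type on $V'$, whose code has length $r-b<n$. Append to this code the neighbours of the $n+b-r$ deleted leaves, in increasing order of the leaves. Each $j$ then occurs $m_j$ times, so the result $w$ lies in $S_M$.

Conversely, given $w\in S_M$, decode its first $r-b$ letters as a structure on $V'$. Attach the vertices of $V\setminus V'$, in increasing order, to the remaining letters. This gives a structure with multiset $M$, whose leaves are therefore exactly the vertices of $V\setminus V'$. The two constructions are mutually inverse.

Since $r=R_w(n)$ and the code of the pruned structure is a prefix of $w$, the recursion and the stopping rule follow by induction.
\end{proof}

\begin{example}
In the digraph of $(2,3,1,1,4,4,6,2)$, pruning deletes $\{5,7,8\}$, then $\{6\}$, then $\{4\}$. The code is $w=(2,3,1\mid 1\mid 4\mid 4,6,2)$. Iterating $R_w$ gives $8\to5\to4\to3\to3$, so the height is $3$ and there are $3$ cyclic points.
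\end{example}

From now on $w$ is uniform in $S_M$ and the structure is the one with code $w$. Write $R=R_w$, and let $K=\max\{s:R(s)=s\}$ be the number of terminal closers. The part of the next statement about type $0$ recovers enumerative results of \cite{BBWY}.

\begin{corollary}\label{cor:K}
In type $0$ there are $K$ cyclic points, and given the function $R$ the digraph is connected with probability $1/K$. In type $1$ we have $H\ge K$.
\end{corollary}

\begin{proof}
We have $R(s)=s$ for $s\le K$, and $K\le R(s)<s$ for $s>K$. By \eqref{eq:rec}, $s_H=K$ in type $0$ and $H\ge K$ in type $1$. Permuting the first $K$ letters of $w$ preserves $R$ and produces all $K!$ permutations of the cyclic points, of which $(K-1)!$ are single cycles.
\end{proof}

\section{Bounds for every multiset}\label{sec:bounds}
We exclude the trivial multiset $M=[n]$. Put
\[
 \sigma^2=\sum_j m_j(m_j-1),\qquad \tau=\frac n\sigma,
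\]
so that $1<\tau<n$. For real $s\in[0,n]$ define
\[
 \rho(s)=\sum_{j:\,m_j\ge1}\Bigl(1-\Bigl(1-\frac sn\Bigr)^{m_j}\Bigr),\qquad \delta(s)=s-\rho(s).
\]
These approximate the numbers of distinct values and of repeats in a prefix of length $s$. Let
\[
 q_0=n,\qquad q_{t+1}=\rho(q_t),\qquad h(y)=\min\{t\ge0:q_t\le y\},\qquad h_*=h(\tau).
\]
Then $q_t/n$ is the survival probability $Q(t)$ of the introduction, and $h_*$ is the first $t$ with $Q(t)\le1/\sigma$. The letters $c$ and $C$ denote positive absolute constants that may change from line to line.

\begin{theorem}\label{thm:main}
For every $M$, each of the three types, and every $0<y\le n$,
\[
 \IP\bigl(h(y)-1\le H\le h(y)+y\bigr)\ge1-Ce^{-c\delta(y)}.
\]
Moreover, for all $x\ge0$,
\begin{equation}\label{eq:main}
 \IP\bigl(|H-h_*|>x\tau\bigr)\le Ce^{-cx}.
\end{equation}
\end{theorem}

\begin{remark}
Label the vertices of a simply generated tree at random and forget the order of siblings. Given the number of children of each vertex, the result is uniform. So Theorem~\ref{thm:main} holds for every weight sequence and every size, conditionally on the degrees.
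\end{remark}

The proof compares the iterates of $R-b$ with those of $\rho$ in the metric
\begin{equation}\label{eq:metric}
 d(x,y)=\Bigl|\int_x^y\frac{\Di u}{\delta(u)}\Bigr|\qquad(0<x,y\le n).
\end{equation}
In this metric, errors made in earlier steps are never amplified.

\begin{lemma}\label{lm:det}
The functions $\rho(s)$ and $\delta(s)/s$ are nondecreasing, while $\rho(s)/s$ and $\delta(s)/s^2$ are nonincreasing. Also
\begin{equation}\label{eq:delta}
 \delta(s)\le\frac{s^2}{2\tau^2}\quad(0\le s\le n),\qquad \delta(s)\ge\frac{s}{2e\tau}\quad(\tau\le s\le n).
\end{equation}
For $0<x\le y\le n$,
\begin{equation}\label{eq:contract}
 d(\rho(x),\rho(y))\le d(x,y),\qquad h(x)\le h(y)+d(x,y)+1.
\end{equation}
\end{lemma}

\begin{proof}
Clearly $\rho$ is increasing. We have $\delta(0)=\delta'(0)=0$, and
\[
 \delta''(s)=\frac1{n^2}\sum_{j:\,m_j\ge2}m_j(m_j-1)\Bigl(1-\frac sn\Bigr)^{m_j-2}
\]
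is nonnegative and nonincreasing. This gives the monotonicity statements and the first bound in \eqref{eq:delta}. Since $m_j-1\le\sigma$, for $s\le\tau$ the last factor is at least $(1-1/\sigma)^{\sigma-1}\ge1/e$. Hence $\delta(\tau)\ge1/(2e)$, and the second bound follows.

By convexity,
\[
 \delta(\rho(s))=\delta(s-\delta(s))\ge\delta(s)-\delta'(s)\delta(s)=\rho'(s)\delta(s).
\]
Integrating $\rho'(s)/\delta(\rho(s))\le1/\delta(s)$ gives the first part of \eqref{eq:contract}. The second holds because $d(\rho(s),s)\ge1$ for all $s$.
\end{proof}

For $\lambda\ge1$ write $\err(\mu)=\lambda+\lambda^{1/3}\mu^{2/3}$. This function is increasing, and $\err(\mu)/\mu$ is decreasing.

\begin{lemma}\label{lm:conc}
For every $\lambda\ge1$ there is an event $\mathcal E_\lambda$ of probability at least $1-Ce^{-c\lambda}$ on which
\[
 |R(s)-\rho(s)|\le C\err\bigl(\min\{\rho(s),\delta(s)\}\bigr)\qquad\text{for all }s\in[n].
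\]
\end{lemma}

\begin{proof}
Give the $n$ elements of $M$ independent uniform arrival times in $[0,n]$, and let $w$ list them in order of arrival. Let $N(x)$ be the number of arrivals by time $x$, let $V(x)$ be the number of distinct values among them, and put $D(x)=N(x)-V(x)$. These three processes are nondecreasing, with means $x$, $\rho(x)$ and $\delta(x)$.

Let $Z$ be one of them at a fixed time, and let $\mu=\IE Z$. Removing one arrival lowers $Z$ by $0$ or $1$, and it lowers $Z$ for at most $2Z$ of the arrivals. Thus $Z$ is a $(2,0)$-self-bounding function of independent variables. For such functions, McDiarmid and Reed \cite{MR} proved that
\begin{equation}\label{eq:MR}
 \IP(|Z-\mu|\ge a)\le2\exp\Bigl(-\frac{a^2}{4\mu+4a}\Bigr)\qquad(a>0).
\end{equation}
Apply this at the times where $\mu=\lambda k^3$, $k=1,2,\dots$, with $a=\lambda k^2$. The $k$th failure probability is at most $2e^{-\lambda k/8}$. At times $0$ and $n$ we have $Z=\mu$. By monotonicity, with probability at least $1-Ce^{-c\lambda}$, all three processes satisfy $|Z-\mu|\le8\err(\mu)$ at all times. Call this event $\mathcal E_\lambda$.

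The assertion is trivial for $s\le C_1\lambda$, where $C_1$ is a large constant. For larger $s$, let $x$ be the time of the $s$th arrival. The bound for $N$ gives $|x-s|\le16\err(s)\le s/2$. Let $f$ be $\rho$ or $\delta$. Since $f$ is nondecreasing and $f(u)/u^2$ is nonincreasing, we get $f(x)\le4f(s)$ and
\[
 |f(x)-f(s)|\le3f(s)\frac{|x-s|}{s}\le48f(s)\frac{\err(s)}{s}\le48\err(f(s)).
\]
Now $R(s)=V(x)$ and $s-R(s)=D(x)$, so $|R(s)-\rho(s)|\le C\err(f(s))$ for both choices of $f$.
\end{proof}

The next lemma concerns the recursion and stopping rule of Theorem~\ref{thm:code}. We allow any integer $b\le2$, since negative values will be useful in Section~\ref{subsec:scaling}.

\begin{lemma}\label{lm:shadow}
There is an absolute constant $\eps_0>0$ with the following property. Let $0<y\le n$ and $0<\eps\le\eps_0$, and suppose that $\lambda=\eps^3\delta(y)\ge\max\{1,|b|\}$. On $\mathcal E_\lambda$ there is a first time $T\le H$ with $\rho(s_T)<y$, and
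\begin{enumerate}
\item $s_t-s_{t+1}\ge\delta(s_t)/2$ for $t<T$;
\item $d(s_t,q_t)\le C\eps y/\delta(y)$ for $t\le T$;
\item $h(2y)-1\le T\le h(y/2)$ and $R(s_T)\le2y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a step from $s$ to $s'=R(s)-b$, where $\rho(s)\ge y$. Then $\mu=\min\{\rho(s),\delta(s)\}$ is at least $\delta(y)$. If $\eps_0$ is small, Lemma~\ref{lm:conc} gives
\begin{equation}\label{eq:step}
 |s'-\rho(s)|\le C\eps\mu\Bigl(\frac{\delta(y)}{\mu}\Bigr)^{1/3}\le\frac\mu2.
\end{equation}
Hence $s-s'\ge\delta(s)/2$ and $s'\ge\rho(s)/2>0$. The recursion therefore does not stop at $s$. This proves that $T\le H$ exists and that (1) holds. Since $\delta(\rho(s)/2)\ge\delta(\rho(s))/4$, we also have
\[
 d(s',\rho(s))\le\frac{4|s'-\rho(s)|}{\delta(\rho(s))}.
\]
By \eqref{eq:contract} and the triangle inequality, $d(s_t,q_t)$ is at most the sum of these errors over the first $t$ steps. We split the steps into two classes.

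First suppose that $\delta(s)\le\rho(s)$. Then $\rho(s)\ge s/2$ and $\delta(\rho(s))\ge\delta(s)/4$, so the error is at most
\[
 C\eps\bigl(\delta(y)/\delta(s)\bigr)^{1/3}\le C\eps(y/s)^{1/3}.
\]
By (1), the number of steps starting in $[2^ky,2^{k+1}y)$ is at most
\[
 1+\frac{2^{k+1}y}{\delta(2^ky)}\le\frac{3y}{\delta(y)}.
\]
Summing over $k\ge0$, these steps contribute at most $C\eps y/\delta(y)$.

Now suppose that $\rho(s)<\delta(s)$. Since $\delta(\rho(s))\ge\rho(s)\delta(y)/y$ and $\delta(y)\le y$, the error is at most
\[
 C\eps\,\frac{y}{\delta(y)}\Bigl(\frac{y}{\rho(s)}\Bigr)^{1/3}\le C\eps\,\frac{y}{\delta(y)}\Bigl(\frac{y}{s'}\Bigr)^{1/3}.
\]
Here $y/2\le s'\le\frac32\rho(s)\le\frac34s$. So the values $s'$ for successive steps of this class decrease geometrically, and these steps also contribute at most $C\eps y/\delta(y)$. This proves (2).

Decrease $\eps_0$ so that the bound in (2) is at most $y/(4\delta(y))$. By \eqref{eq:contract},
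\[
 d(\rho(s_t),q_{t+1})\le\frac{y}{4\delta(y)}\qquad(t\le T).
\]
We have $d(y/2,y)\ge y/(2\delta(y))$, and $d(y,2y)\ge y/(4\delta(y))$ if $2y\le n$. Taking $t=T$ gives $q_{T+1}\le2y$. If $T\ge1$, taking $t=T-1$ gives $q_T>y/2$. These are the bounds on $T$ in (3). Finally, $R(s_T)\le y+C\err(y)\le2y$, because $\lambda\le\eps^3y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For the first assertion we may assume that $\delta(y)$ exceeds a large absolute constant. Apply Lemma~\ref{lm:shadow} with $\eps=\eps_0$ at the levels $y/2$ and $y/4$. Since $\delta(y/4)\ge\delta(y)/16$, both applications succeed with probability at least $1-Ce^{-c\delta(y)}$.

At level $y/2$ we get $H\ge T\ge h(y)-1$. At level $y/4$, either $H=T$ or $s_{T+1}\le y/2$. Each round deletes at least one vertex, so by \eqref{eq:contract}
\[
 H\le h(y/8)+1+\frac y2\le h(y)+2+\frac{64y}{\delta(y)}+\frac y2\le h(y)+y.
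\]

For \eqref{eq:main}, let $1\le x\le\sigma$ and take $y=x\tau$. Lemma~\ref{lm:det} gives $\delta(y)\ge x/(2e)$ and
\begin{equation}\label{eq:log}
 0\le h_*-h(x\tau)\le1+2e\tau\log x.
\end{equation}
Hence $|H-h_*|\le8x\tau$ with probability at least $1-Ce^{-cx}$. For $x\ge\sigma$ this bound always holds, since $H\le n=\sigma\tau$ and $h_*\le1+2e\tau\log\sigma$. Rescaling $x$ completes the proof.
\end{proof}

\begin{corollary}\label{cor:mean}
For every $M$ and each type, $|\IE H-h_*|\le C\tau$ and $\operatorname{Var}H\le C\tau^2$. Along any sequence with $\tau=o(h_*)$, we have $H/h_*\to1$ in probability. For rooted trees,
\[
 c(h_*+\tau)\le\IE H\le C(h_*+\tau).
\]
\end{corollary}

\begin{proof}
Only the last lower bound needs more than \eqref{eq:main}. Two given letters of $w$ agree with probability $\sigma^2/(n(n-1))$, so
\begin{equation}\label{eq:birthday}
 \IP(K<k)\le\frac{k^2}{2\tau^2}\qquad(k\in[n]).
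\end{equation}
Taking $k=\lfloor\tau\rfloor$ and using Corollary~\ref{cor:K} gives $\IE H\ge\tau/4$. Then $h_*\le\IE H+C\tau\le C\,\IE H$.
\end{proof}

\begin{example}\label{ex:gauss}
Let $\ell=\delta(n)$, the number of $j\in[n]$ with $m_j=0$. Lemma~\ref{lm:det} gives $\delta(s)\ge\ell s^2/n^2$, and hence
\begin{equation}\label{eq:leaves}
 h(y)\le1+\frac{n^2}{\ell y}.
\end{equation}
Taking $y=xn/\sqrt\ell$ in Theorem~\ref{thm:main} yields $\IP(H>3xn/\sqrt\ell)\le Ce^{-cx^2}$ for $x\ge1$. When a positive proportion of the vertices are leaves, this is a sub-Gaussian bound on the scale $\sqrt n$, as in \cite{ABD}.
\end{example}

\begin{example}
Suppose that the empirical distribution of $m_1,\dots,m_n$ converges to a law of mean $\alpha\in(0,1)$, and that $\max_jm_j\sim(1-\alpha)n$. Then $\tau$ is bounded, so $H-h_*$ is tight. We have $\rho(s)\le1+(\alpha+o(1))s$. For each $\zeta>0$ there is $\eta>0$ such that $\rho(s)\ge(\alpha-\zeta)s$ for $s\le\eta n$ and large $n$. Together with \eqref{eq:log}, this gives $h_*\sim\log n/\log(1/\alpha)$. For Galton--Watson trees with regularly varying offspring laws, this growth rate is due to Kortchemski \cite{Kortchemski}.
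\end{example}

\section{Asymptotic analysis}\label{sec:aa}
We now consider a sequence of multisets, labelled so that $m_1\ge m_2\ge\cdots$, with
\begin{equation}\label{eq:regime}
 \sigma\to\infty,\qquad\tau\to\infty,\qquad m_j/\sigma\to\theta_j\quad(j\ge1).
\end{equation}
The last condition can always be arranged by passing to a subsequence. Bounded $\sigma$ means that there are boundedly many leaves. For bounded $\tau$, Theorem~\ref{thm:main} shows that the integer $H-h_*$ is tight, and we do not identify its limit laws.

Put $\theta_0^2=1-\sum_{j\ge1}\theta_j^2$. Let $\Pi_0,\Pi_1,\dots$ be independent Poisson processes of rate one, and define
\begin{align*}
 \Xi(u)&=\Pi_0\Bigl(\frac{\theta_0^2u^2}2\Bigr)+\sum_{j\ge1}\bigl(\Pi_j(\theta_ju)-1\bigr)_+,\\
 \Psi(u)&=\IE\,\Xi(u)=\frac{\theta_0^2u^2}2+\sum_{j\ge1}\bigl(e^{-\theta_ju}-1+\theta_ju\bigr).
\end{align*}
This is the process of repeats in the birthday problem of Camarri and Pitman \cite{CP}. Let $\xi$ be the time of its first jump. Write $\Delta(s)=\lfloor s\rfloor-R(\lfloor s\rfloor)$.

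\begin{lemma}\label{lm:limit}
Under \eqref{eq:regime}, $\delta(\tau u)\to\Psi(u)$ locally uniformly, and the finite-dimensional distributions of $\Delta(\tau u)$ converge to those of $\Xi(u)$. Almost surely, $\Xi(u)=\Psi(u)+O(\Psi(u)^{2/3})$ as $u\to\infty$.
\end{lemma}

\begin{proof}
In the notation of the proof of Lemma~\ref{lm:conc}, $D(\tau u)=\sum_j(B_j(u)-1)_+$. The counting processes $B_j$ are independent, and $B_j(u)$ is binomial with parameters $m_j$ and $u/\sigma$. For fixed $j$, $B_j$ converges to $\Pi_j(\theta_j\,\cdot)$.

Let $J\to\infty$ sufficiently slowly. The sum over $j\le J$ then converges, in distribution and in expectation, to the sum in the definition of $\Xi$. Moreover $m_{J+1}/\sigma\to0$ and, for fixed $u$,
\[
 \sum_{j>J}\IE\binom{B_j(u)}2\to\frac{\theta_0^2u^2}2,\qquad
 \sum_{j>J}\IE\binom{B_j(u)}3\le\frac{u^3m_{J+1}}\sigma\to0.
\]
We have $\binom B2-\binom B3\le(B-1)_+\le\binom B2$. So the terms with $j>J$ are independent, uniformly small in mean, and with high probability all at most $1$. Their total mean tends to $\theta_0^2u^2/2$. By the Poisson limit theorem their sum converges to $\Pi_0(\theta_0^2u^2/2)$. Since $\Delta(N(x))=D(x)$ and $N(\tau u)/\tau\to u$ in probability, the first two assertions follow by monotonicity.

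Inequality \eqref{eq:MR} passes to the limit $\Xi(u)$. Apply it where $\Psi(u)=k^3$, with $a=k^2$. The Borel--Cantelli lemma and monotonicity give the last assertion.
\end{proof}

By Lemma~\ref{lm:det}, $\Psi(u)/u$ is nondecreasing, and $u/(2e)\le\Psi(u)\le u^2/2$ for $u\ge1$.

\subsection{Limit laws}

\begin{theorem}\label{thm:limit}
Under \eqref{eq:regime}, the height of a uniform structure of type $b$ satisfies
\[
 \frac{H-h_*}{\tau}\dto Y_b:=\lim_{A\to\infty}\left(\int_0^A\frac{\mathbf 1\{b+\Xi(u)>0\}}{b+\Xi(u)}\Di u-\int_1^A\frac{\Di u}{\Psi(u)}\right),
\]
where the first integrand is $0$ when the indicator vanishes. All moments converge. The limit defining $Y_b$ exists almost surely and is not constant.
\end{theorem}

\begin{remark}
Consequently, whenever $\sigma,\tau\to\infty$, the standard deviation of $H$ has exact order $\tau$, and $H/h_*\to1$ in probability if and only if $\tau=o(h_*)$.
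\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Write $Y_{b,A}$ for the expression in parentheses. By Lemma~\ref{lm:limit}, the two integrands almost surely differ by $O(\Psi(u)^{-4/3})=O(u^{-4/3})$. Hence $Y_b$ exists.

Fix a large $A$, and apply Lemma~\ref{lm:shadow} with $y=A\tau$ and $\eps=\delta(y)^{-1/6}$. For large $n$ we have $4y\le n$ and $A/(2e)\le\delta(y)\le A^2/2$. We work on $\mathcal E_\lambda$, which has probability at least $1-Ce^{-c\sqrt A}$. There
\begin{equation}\label{eq:close}
 d(s_T,q_T)\le C\eps y/\delta(y)\le CA^{-1/6}\tau.
\end{equation}
On $[0,4y]$ both $\delta$ and $\Delta$ are $O_A(1)$. Since $\rho(s_T)<y$, it follows that $s_T\le y+O_A(1)$, and in particular $T\ge1$. Since $s_{T-1}\ge y$, we also have $s_T\ge R(\lceil y\rceil)-b\ge y-O_A(1)$. So $s_T=y+O_A(1)$. As $\eps$ is small, \eqref{eq:close} then gives $q_T\in[y/4,4y]$.

A random step from $s$ has length $b+\Delta(s)$. After time $T$, all but $O_A(1)$ of the steps lie in intervals on which $\Delta$ is constant. Therefore
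\[
 H-T=\int_0^y\frac{\mathbf 1\{b+\Delta(s)>0\}}{b+\Delta(s)}\Di s+O_A(1).
\]
A deterministic step from $s\in[\tau,4y]$ satisfies
\begin{equation}\label{eq:unit}
 1\le d(\rho(s),s)\le\frac{\delta(s)}{\delta(\rho(s))}\le\Bigl(\frac s{\rho(s)}\Bigr)^2=1+O_A(1/\tau).
\end{equation}
With \eqref{eq:close}, this gives
\[
 h_*-T=d(\tau,q_T)+O_A(1)=\int_\tau^y\frac{\Di s}{\delta(s)}+O(A^{-1/6}\tau)+O_A(1).
\]
Subtract and divide by $\tau$. By Lemma~\ref{lm:limit}, outside an event of probability $Ce^{-c\sqrt A}$, the variable $(H-h_*)/\tau$ is within $CA^{-1/6}+o(1)$ of a variable that converges in distribution to $Y_{b,A}$. Letting $A\to\infty$ proves the convergence. The moments converge by \eqref{eq:main}.

Finally, choose $j\ge0$ with $\theta_j>0$, and add to $\Pi_j$ an independent uniform point of $[0,1]$. The new law is absolutely continuous with respect to the old one. With positive probability the new point only adds a jump to $\Xi$ after time $\xi$, which strictly decreases $Y_b$. So $Y_b$ is not almost surely constant.
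\end{proof}

\begin{example}\label{ex:brown}
If $m_1=o(\sigma)$, then $\theta_0=1$. The jumps of $\Xi$ are at $\sqrt{2\Gamma_k}$, where $\Gamma_1<\Gamma_2<\cdots$ are the points of $\Pi_0$. With $\Gamma_0=0$,
\[
 Y_b+2=\sum_{k\ge0,\ k+b>0}\frac{\sqrt{2\Gamma_{k+1}}-\sqrt{2\Gamma_k}}{k+b}.
\]
The $k$th numerator has mean $\sqrt{\pi/2}\,\binom{2k}k4^{-k}$. For $b=0,1,2$ the series thus has mean $\sqrt{2\pi}\log2$, $\sqrt{2\pi}$ and $\frac23\sqrt{2\pi}$, in agreement with the constants of \cite{FO90}, \cite{RS} and \cite{Szekeres}. These classical laws describe the fluctuations whenever $m_1=o(\sigma)$, even if the height is much larger than $\tau$.
\end{example}

\begin{example}
At the other extreme, let $\theta_1=1$. Then $1+\Xi=\max\{1,\Pi_1\}$. For independent standard exponential variables $E_k$, the sum $\sum_{k=1}^NE_k/k-\log N$ converges to a standard Gumbel variable. Hence $Y_1$ is, up to an additive constant, the sum of a standard exponential and an independent standard Gumbel variable.
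\end{example}

\subsection{Scaling limits}\label{subsec:scaling}
Let $\mathsf T$ be a uniform tree of type $2$, with distances divided by $\tau$. Deleting the leaf $n+2$ and rooting at its neighbour gives a uniform tree of type $1$, so the results below hold for that type too.

We use the following result of Blanc-Renaudie \cite{BR}. Under \eqref{eq:regime}, for each fixed $k$, the subtree of $\mathsf T$ spanned by $k$ uniform leaves converges in distribution to a real tree $\mathcal T_\theta^{(k)}$. The completion of the increasing union of these trees is the \emph{inhomogeneous continuum random tree} $\mathcal T_\theta$. It has a point of infinite degree if $\theta_1>0$, and it is the Brownian continuum random tree of \cite{Aldous}, which is binary, if $\theta_0=1$. In view of the sufficient condition in \cite{BR}, the main novelty of the next theorem is necessity.

\begin{theorem}\label{thm:GH}
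Under \eqref{eq:regime}, the following are equivalent:
\begin{enumerate}
\item $\lim_{A\to\infty}\limsup_{n\to\infty}h(A\tau)/\tau=0$;
\item $\mathsf T\dto\mathcal T_\theta$ in the Gromov--Hausdorff topology on compact metric spaces;
\item the trees $\mathsf T$ are tight in this topology.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (2) implies (3). Suppose that (1) fails. Then there is $\zeta>0$ such that, for every $A$, we have $h(2A\tau)\ge\zeta\tau$ infinitely often. Apply Lemma~\ref{lm:shadow} with $y=A\tau$ and $\eps=\eps_0$. For large $A$, with probability at least $1/2$, we have $T\ge\zeta\tau-1$ and round $T$ deletes at least $\delta(y)/2\ge A/(4e)$ vertices. A path of length $T-1$ hangs from each of these vertices. The far ends of the paths are at mutual distance at least $\zeta$ in $\mathsf T$ once $\tau$ is large. Since $A$ is arbitrary, (3) fails. This argument uses only that $\tau\to\infty$.

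Now assume (1). Protect $k+2$ leaves, and prune only unprotected leaves. By symmetry it does not matter whether the protected leaves are fixed or chosen at random. The number $H_k$ of rounds is the largest distance to the subtree that they span.

A tree with $s+2$ vertices and $r$ non-leaves now has $r+k+2$ vertices after one round. So the proof of Theorem~\ref{thm:code} gives \eqref{eq:rec} with $b=-k$. Here $V'$ also contains the protected leaves, and a tree with no other leaves is given its ordinary type $2$ code. The proof of convergence in distribution in Theorem~\ref{thm:limit} applies to any fixed $b\le2$.

By \eqref{eq:unit}, $(h_*-h(A\tau))/\tau\to\int_1^A\Di u/\Psi(u)$. Hence (1) gives $h_*/\tau\to\int_1^\infty\Di u/\Psi(u)<\infty$, and so
\[
 \frac{H_k}\tau\dto Z_k:=\int_0^\infty\frac{\mathbf 1\{\Xi(u)>k\}}{\Xi(u)-k}\Di u.
\]
Define $v$ by $\Psi(v)=5N$. By Lemma~\ref{lm:limit}, almost surely $\Xi(v)\ge4N$ for large $N$, and then
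\[
 \frac1N\sum_{N<k\le2N}Z_k\le\frac{v(1+\log N)}N+2\int_v^\infty\frac{\Di u}{\Xi(u)}.
\]
The second term tends to $0$ as $N\to\infty$. So does the first, because $N\le v^2$ and
\[
 \frac{v\log v}{2\Psi(v)}\le\int_{\sqrt v}^v\frac{\Di u}{\Psi(u)}\to0.
\]
Thus for each $\zeta>0$ there is a $k$ with $\limsup_n\IP(H_k>\zeta\tau)\le\zeta$. In other words, the subtrees spanned by finitely many leaves approximate $\mathsf T$ in Hausdorff distance, uniformly for large $n$. Their limits $\mathcal T_\theta^{(k)}$ therefore converge in Hausdorff distance to $\mathcal T_\theta$, which is compact, and (2) follows.
\end{proof}

\begin{corollary}
For an arbitrary sequence of multisets, $\mathsf T$ converges in distribution to the Brownian continuum random tree in the Gromov--Hausdorff topology if and only if
\[
 \max_jm_j=o(\sigma)\qquad\text{and}\qquad\lim_{A\to\infty}\limsup_{n\to\infty}\frac{h(A\tau)}\tau=0.
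\]
\end{corollary}

\begin{proof}
Since $\sigma^2\le n\max_jm_j$, the first condition implies \eqref{eq:regime} with $\theta_0=1$. Sufficiency follows from Theorem~\ref{thm:GH}.

Conversely, suppose that the convergence holds. The limit is connected and has more than one point, so $\tau\to\infty$. It has infinitely many leaves, while $\mathsf T$ has at most $\sigma^2+2$, so $\sigma\to\infty$. The first paragraph of the previous proof gives the second condition. Along any subsequence satisfying \eqref{eq:regime}, Theorem~\ref{thm:GH} identifies the limit as $\mathcal T_\theta$. This forces $\theta_1=0$.
\end{proof}

\subsection{Connected multiset permutations and parking functions}
For multisets in which all values have the same fixed multiplicity, \cite{BBWY} found the probability of connectedness and the limit law of the cycle length. Here is the general statement, jointly with the height.

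\begin{corollary}
Under \eqref{eq:regime}, the digraph of a uniform permutation of $M$ is connected with probability $(1+o(1))\,\IE[1/\xi]/\tau$. Conditionally on this event, $\bigl(K/\tau,(H-h_*)/\tau\bigr)$ converges in distribution to the law of $(\xi,Y_0)$ biased by $1/\xi$.
\end{corollary}

\begin{proof}
The first jump of $\Delta$ is at $K+1$, so the proof of Theorem~\ref{thm:limit} gives the unconditional joint convergence to $(\xi,Y_0)$. By Corollary~\ref{cor:K}, conditioning on connectedness biases the law of $R$ by $1/K$. The variables $\tau/K$ are uniformly integrable by \eqref{eq:birthday}.
\end{proof}

\begin{example}
Consider a uniform mapping, parking function or prime parking function of length $n$. Up to order, its nonzero multiplicities are those of $n$ independent uniform draws from $n$, $n+1$ or $n-1$ symbols, respectively. For the last two this follows from the circular symmetry arguments recalled in \cite{BBWY}. With high probability, therefore, $\sigma^2\sim n$, $\max_jm_j=O(\log n)$, and $\ell\sim n/e$. By \eqref{eq:leaves} and \eqref{eq:unit}, $h_*\sim2\sqrt n$. In all three ensembles, $H/\sqrt n$ thus converges to the series of Example~\ref{ex:brown} with $b=0$, jointly with $K/\sqrt n\dto\sqrt{2\Gamma_1}$.
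\end{example}

\end{document}
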